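# Critical behavior in Fortuin–Kasteleyn planar maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cluster sizes of the self-dual Fortuin–Kasteleyn model on a random planar map with $n$ edges, for every cluster weight $q\in(0,4)$. Write $\sqrt q=-2\cos(\pi\beta)$ with $\beta\in(1/2,1)$, and let $\delta=(2\beta+1)/(2\beta-1)$. We prove that the largest cluster has order $n^{\delta/(1+\delta)}$, with exponential bounds on deviations in both directions, and that the cluster of a uniform vertex has at least $k$ vertices with probability of order $k^{-1/\delta}$. This is the magnetic exponent predicted by the Knizhnik–Polyakov–Zamolodchikov relation. As a consequence, the magnetization of the critical Ising and three-state Potts models on these maps has order $n^{5/6}$ and $n^{4/5}$, respectively.

## 1 Introduction and results

We study the sizes of critical clusters when a planar map and a random-cluster configuration on it are sampled together. Much is known about the interfaces of this model through the bijection of Sheffield [21]. The largest interfaces enclose a positive fraction of the map, but the clusters that they bound are far smaller. Their sizes govern the magnetization of the associated Potts model.

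In this paper, we find these sizes up to constants, in maps with a fixed number of edges. Our starting point is the method by which van der Hofstad [16] found the largest component of critical inhomogeneous random graphs.

### 1.1 Fortuin–Kasteleyn maps: the self-dual case

A *map* $\mathfrak m$ is a finite connected multigraph embedded in the sphere and rooted at a corner. We write $v(\mathfrak m)$ for its number of vertices. Given a set $A$ of *open* edges, the *clusters* are the components of the spanning subgraph with edge set $A$. The size of a cluster is its number of vertices.

The *loops* are the boundary components of a thin neighborhood of this subgraph. Every corner is passed by exactly one loop, and the *length* of a loop is the number of corners that it passes. With $k(A)$ the number of clusters, there are $2k(A)+|A|-v(\mathfrak m)$ loops.

The *Fortuin–Kasteleyn (FK) map* with $n$ edges has law
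$$
\mathbb P_n(\mathfrak m,A)=\frac1{\mathcal Z_n}\,q^{\#\mathrm{loops}/2}.\tag{1.1}
$$
Given $\mathfrak m$, this is the random-cluster model at its self-dual point. Throughout, we fix $q\in(0,4)$, and define $\beta\in(1/2,1)$, $\delta$ and $\alpha$ by
$$
\sqrt q=-2\cos(\pi\beta),\qquad \delta=\frac{2\beta+1}{2\beta-1},\qquad \alpha=\frac{\delta}{1+\delta}=\frac12+\frac1{4\beta}.\tag{1.2}
$$
For $q=1,2,3$, this gives $\delta=7,5,4$ and $\alpha=7/8,\,5/6,\,4/5$.

### 1.2 Results

Let $\mathcal C_{\max}$ be a largest cluster, and let $\mathcal C(V_n)$ be the cluster of a uniformly chosen vertex. The constants $c,C>0$ may change from line to line. They depend only on $q$, as do the constants implicit in $\asymp$.

**Theorem 1.1 (Largest critical cluster).** *There exists $b=b(q)$ such that, for all $n\ge1$ and $\omega\ge1$,*
$$
\mathbb P_n\big(\omega^{-1}n^{\alpha}\le|\mathcal C_{\max}|\le\omega n^{\alpha}\big)\ge1-b\,\mathrm e^{-\omega/b}.
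$$

**Theorem 1.2 (Cluster tail and expected cluster size).**

*(a) There exists $b=b(q)$ such that $\mathbb P_n(|\mathcal C(V_n)|\ge k)\asymp k^{-1/\delta}$, uniformly for $1\le k\le n^\alpha/b$.*

*(b) $\mathbb E_n|\mathcal C(V_n)|\asymp n^{(\delta-1)/(\delta+1)}$.*

*(c) For every $k$, the limit $\lim_{n\to\infty}\mathbb P_n(|\mathcal C(V_n)|\ge k)$ exists. It is asymptotic to $ck^{-1/\delta}$ as $k\to\infty$, for some $c=c(q)>0$.*

The proofs require, and give, the order of the partition function.

**Theorem 1.3 (Partition function).** $\ \mathcal Z_n\asymp\big(8(2+\sqrt q)\big)^n\,n^{-1-1/\beta}$.

For $q\in\{2,3\}$, the self-dual Potts model is a map with $n$ edges together with a coloring of its vertices by $\{1,\dots,q\}$. Its weight is $q^{-v(\mathfrak m)/2}(1+\sqrt q)^{\#\text{monochromatic edges}}$. Let $M_n$ be the number of vertices of color 1, minus $v(\mathfrak m)/q$.

**Corollary 1.4 (Critical magnetization).** *For $q\in\{2,3\}$, we have $\mathbb E[M_n^2]\asymp n^{2\alpha}$, and*
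$$
\lim_{\omega\to\infty}\liminf_{n\to\infty}\mathbb P\big(\omega^{-1}n^\alpha\le|M_n|\le\omega n^\alpha\big)=1 .
$$

### 1.3 Discussion and related results

**The KPZ prediction.** Let $\kappa=4/\beta$. The continuum counterpart of a critical FK cluster in the plane is the $\mathrm{CLE}_\kappa$ gasket. It has dimension $2-2x$, where $x=(8-\kappa)(3\kappa-8)/(64\kappa)$; see [20]. The relation of Knizhnik, Polyakov and Zamolodchikov [17] predicts that clusters in a map with $n$ edges have size $n^{1-\Delta}$, where $x=\beta\Delta^2+(1-\beta)\Delta$. The positive solution is $\Delta=1-\alpha$. Our results confirm this prediction for all $q\in(0,4)$.

**Loops and perimeters.** Berestycki, Laslier and Ray [3] and Gwynne, Mao and Sun [14] found tail exponents for loops and the regions that they enclose in the infinite FK map. We use the reduced walk of [3].

Berestycki and Da Silva [2] obtained exact asymptotics for perimeters, confirming predictions of Gaudin and Kostov [13]. The asymptotics in Lemma 3.2 are due to them. We include a short proof, based on a real form of the classical quadratic relation for the resolvent of the $O(n)$ model.

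Gwynne and Sun [15] proved Theorem 1.3 up to a factor $n^{o(1)}$, and developed local estimates for the finite model. For $q=1,2,3$, the generating function is algebraic [4]. For recent work on the large-scale geometry at $q=2$, see [23]. To our knowledge, the order of the largest cluster was not previously determined for general $q$.

**Percolation and the Ising model.** Ménard [19] proved the cluster tail $k^{-1/7}$ for site percolation on the infinite triangulation, and Albenque and Ménard [1] treated Ising spin clusters. As they do, we use the fact that a cluster is a Boltzmann map [8, 18], together with the formula for pointed Boltzmann maps.

Bernardi, Curien and Miermont [5] conjectured the order $n^{7/8}$ for percolation on finite triangulations. Our case $q=1$ has this exponent, but concerns general maps. For the Ising model on tetravalent maps, the value $\delta=5$ goes back to Boulatov and Kazakov [9]; see Tokka [22] for a rigorous treatment. These exact solutions are specific to $q=2$.

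**The moment method.** In [16], following [7], the largest cluster is controlled through the number $Z_{\ge k}$ of vertices in clusters of size at least $k$. A cluster tail $k^{-1/\delta}$ then yields a largest cluster of order $n^{\delta/(1+\delta)}$. The tail itself is obtained from the Otter–Dwass formula and Fourier estimates for a heavy-tailed walk.

We use the same ingredients, but the edges are now dependent. Independence is available in Sheffield's encoding only before conditioning on an event of probability of order $n^{-1-1/\beta}$. Our main new step removes this conditioning at a constant cost. We root the map on its longest loop and apply a two-dimensional Otter–Dwass formula.

**What remains open.** We do not prove that $n^{-\alpha}|\mathcal C_{\max}|$ converges in distribution. We also do not treat $q=4$, where logarithmic corrections are expected, or parameters away from the self-dual point.

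## 2 Strategy of the proof

In Section 2.1, we express clusters and loops in terms of a random word. In Section 2.2, we reduce our results to two key propositions.

### 2.1 Words, steps and clusters

A *word* is a string of *burgers* $\mathsf h,\mathsf c$ and *orders* $\mathsf H,\mathsf C,\mathsf F$, processed from left to right. A burger is put on a stack. The order $\mathsf H$ removes the highest $\mathsf h$, the order $\mathsf C$ removes the highest $\mathsf c$, and $\mathsf F$ removes the top burger. An order is *matched* to the burger that it removes, if there is one. Letters that are matched in a subword remain matched in the whole word. A word is *balanced* when all its letters are matched.

An $\mathsf h$-*excursion* is a subword that starts with an $\mathsf h$ and ends with the $\mathsf F$ matched to it, and $\mathsf c$-excursions are defined likewise. Every burger and every $\mathsf F$ of an excursion is matched inside it. Thus, two excursions are nested or disjoint, and the only unmatched letters of a $\mathsf c$-excursion are $\mathsf H$'s.

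A *step* is an excursion or a single letter other than $\mathsf F$. A word without unmatched $\mathsf F$ splits uniquely into steps, which we number from right to left. An $\mathsf h$ is *free* in a word $x$ when it lies in no $\mathsf h$-excursion of $x$. We write $\Phi(x)$ for the number of free letters.

For an excursion $e$, let $e^-$ be $e$ without its final $\mathsf F$, and let $\mathcal L(e)$ be the number of steps of $e^-$. For an $\mathsf h$-excursion, let $Y(e)=\Phi(e^-)$.

**The bijection.** Take a balanced word $x$ of length $2n$, and replace each $\mathsf F$ by $\mathsf H$ or $\mathsf C$ according to its match. The result is Mullin's code of a map with a spanning tree. The tour of the tree visits the $2n$ corners in turn. It records $\mathsf h,\mathsf H$ for the two passages along a tree edge, and $\mathsf c,\mathsf C$ for the two crossings of any other edge. Declare the tree edges open, and then reverse the status of every edge whose order was an $\mathsf F$. By [21, Section 4], this is a bijection onto the pairs $(\mathfrak m,A)$ with $n$ edges. It has two consequences.

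* Reversing the edge of an excursion detaches the part of the tour between its two ends. Hence, the root loop has length equal to the number of steps of $x$, and the other loops have lengths $\mathcal L(e)$, one for each excursion $e$.
* The letters $\mathsf h$ are the non-root vertices. Closing the edges of the $\mathsf h$-excursions cuts the tree into pieces. The edge of a $\mathsf c$-excursion joins two vertices that are already connected by edges of type $(\mathsf h,\mathsf H)$. Hence, the cluster sizes are $1+\Phi(x)$ and the numbers $Y(e)$, one for each $\mathsf h$-excursion $e$.

**The random word.** Let $p=\sqrt q/(2+\sqrt q)\in(0,1/2)$. Under $\mathbb P$, let $X_1,X_2,\dots$ be i.i.d. letters, equal to $\mathsf h,\mathsf c,\mathsf H,\mathsf C,\mathsf F$ with probabilities $\frac14,\frac14,\frac{1-p}4,\frac{1-p}4,\frac p2$. We write $X^{(m)}=X_m\cdots X_1$, so that the word grows to the left. Let $\Pi_n$ be the probability that $X^{(2n)}$ is balanced. Since $2p/(1-p)=\sqrt q$, the word conditioned to be balanced encodes $\mathbb P_n$, and
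$$
\mathcal Z_n=\sqrt q\,\big(8(2+\sqrt q)\big)^n\,\Pi_n.\tag{2.1}
$$

Orders minus burgers form a simple random walk. An $\mathsf F$ is matched at the latest when the letters to its left contain more burgers than orders, so almost surely every $\mathsf F$ is matched. By the strong Markov property, the steps of the infinite word are i.i.d.

We call $\mathsf h$, $\mathsf H$ and $\mathsf c$-excursions *primal* steps, and the other steps *dual*. The two kinds are equally likely, and are mirror images in law. For a step, we write

* $\xi\ge-1$ for its number of orders minus its number of burgers;
* $\eta$ for its number of letters, and $\nu=(\eta-\xi)/2$ for its number of burgers;
* $\zeta$ for its number of free letters, which is zero for a dual step.

Let $\mathbf S_L\in\mathbb Z^2$ have as coordinates the sums of $\xi$ over the primal and over the dual steps among the first $L$ steps. Let $\mathbf R_L=(\mathbf S_L,\nu_1+\dots+\nu_L)$.

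As long as $\mathbf S$ stays in the quadrant $\mathbb Z_{\ge0}^2$, its coordinates count the unmatched $\mathsf H$'s and $\mathsf C$'s. Therefore, a string of steps is balanced precisely when its walk stays in the quadrant and ends at the origin. Further, an excursion consists of an $\mathsf F$ and the steps to its left, up to and including the first exit of their walk from the quadrant. It is an $\mathsf h$-excursion when the primal coordinate exits.

### 2.2 Reduction of the proof to two key propositions

The first proposition concerns the unconditioned word. Define
$$
\mu(i)=\mathbb P(\text{the first step is an $\mathsf h$-excursion $e$ with }Y(e)=i),\qquad \bar\mu(k)=\sum_{i\ge k}i\mu(i).
$$
For a word $x$, let $\Sigma(x)=\Phi(x)^2+\sum_eY(e)^2$, where the sum runs over the $\mathsf h$-excursions of $x$.

**Proposition 2.1 (Clusters in the unconditioned word).**

*(a) $\bar\mu(1)=1/4$, and $\bar\mu(k)\sim ck^{-1/\delta}$ as $k\to\infty$.*

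*(b) For all integers $m,r\ge1$, $\ \|\Sigma(X^{(m)})\|_r\le Cr^2m^{2\alpha}$.*

*(c) There exist $A,c_0>0$ such that, for all $k\ge1$, the word $X^{(\lceil Ak^{1/\alpha}\rceil)}$ contains a primal step with $\zeta\ge k$ with probability at least $c_0$.*

The second proposition removes the conditioning. For $L\ge1$, let
$$
\mathcal A_L=\{\mathbf R_{L+2}=(-1,-1,n+2)\}.
$$
Let $x_1$ be the word formed by the first $\lfloor L/2\rfloor+1$ steps, and $x_2$ the word formed by the remaining ones among the first $L+2$ steps. We call $x_1,x_2$ the *halves*. They are independent, and on $\mathcal A_L$ they have $2n+2$ letters in total.

On $\mathcal A_L$, the *cluster sizes* are defined to be $\Phi(x_1)+\Phi(x_2)$ and the numbers $Y(e)$. The *loop lengths* are $L$ and the numbers $\mathcal L(e)$. Here $e$ runs over the $\mathsf h$-excursions, respectively all excursions, of the two halves.

**Proposition 2.2 (Removing the conditioning).** *We have $\Pi_n\asymp n^{-1-1/\beta}$. Further, let $G\ge0$ be a function of the multiset of cluster sizes, and let $H\ge0$ be a function of a word. Suppose that $G\le H(x_1)+H(x_2)$ on $\mathcal A_L$, for every $L$. Then*
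$$
\mathbb E_n[G]\le C\,\|H^*\|_2,
$$
*where $H^*$ is the maximum of $H(X^{(m)})$ over those $m\le2n+2$ at which a step ends, and $\max\varnothing=0$.*

Theorem 1.3 follows from Proposition 2.2 and (2.1). We now prove the other results.

**Upper bounds in Theorems 1.1–1.2.** When a step ends at $m\le2n+2$, the free letters of $X^{(m)}$ remain free in $X^{(2n+2)}$. Hence, $\Sigma(X^{(m)})\le\Sigma(X^{(2n+2)})$.

Let $\Sigma_n$ be the sum of the squared cluster sizes. On $\mathcal A_L$, it is at most $2\Sigma(x_1)+2\Sigma(x_2)$. We apply Proposition 2.2 with $H=2\Sigma$, and with $H=\mathbb 1\{\Sigma\ge\omega^2n^{2\alpha}/4\}$. By Proposition 2.1(b), and Markov's inequality with $r$ a small multiple of $\omega$,
$$
\mathbb E_n[\Sigma_n]\le Cn^{2\alpha},\qquad \mathbb P_n(|\mathcal C_{\max}|\ge\omega n^\alpha)\le C\mathrm e^{-c\omega}.\tag{2.2}
$$

Next, let $k\le n^\alpha$, and take $G=Z_{\ge k}$ and $H(x)=\Phi(x)+\sum_eY(e)\mathbb 1\{Y(e)\ge k\}$. Then $H^*\le H(X^{(2n+2)})$. Cut this word into blocks of length at most $m=\lceil k^{1/\alpha}\rceil$. A letter counted by $H$ is either free in its block, or belongs to a cluster of size at least $k$ whose excursion lies in that block. Therefore, $H^*$ is at most the sum of $\Phi+\Sigma/k$ over the blocks. Since $\Phi\le\sqrt\Sigma$,
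$$
\mathbb E_n[Z_{\ge k}]\le C\frac nm\Big(m^\alpha+\frac{m^{2\alpha}}k\Big)\le Cnk^{-1/\delta}.\tag{2.3}
$$

**Lower bounds in Theorems 1.1–1.2.** On $\mathcal A_L$, one half has at least $n$ letters. Cut its first $n$ letters into $N=\lfloor n/m\rfloor$ blocks of length $m=\lceil Ak^{1/\alpha}\rceil$. Call a block *good* when it contains a primal step with $\zeta\ge k$. The free letters of such a step lie in one cluster, because excursions are nested or disjoint. Thus, every good block contributes at least $k$ to $Z_{\ge k}$.

Let $H(x)$ indicate that $x$ has at least $n$ letters and fewer than $c_0N/2$ good blocks. In the infinite word, the blocks are independent, so $\mathbb E[H^*]\le\mathrm e^{-cN}$ by Proposition 2.1(c). Since $1/\alpha=1+1/\delta$, Proposition 2.2 gives, for all $n,k\ge1$,
$$
\mathbb P_n\big(Z_{\ge k}<cnk^{-1/\delta}\big)\le C\exp(-cnk^{-1/\alpha}).\tag{2.4}
$$
The event $|\mathcal C_{\max}|<k$ is the event $Z_{\ge k}=0$. Taking $k=\lceil n^\alpha/\omega\rceil$ in (2.4), and using (2.2), proves Theorem 1.1.

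For Theorem 1.2, note that $v(\mathfrak m)=Z_{\ge1}\le n+1$. By (2.4), $v(\mathfrak m)\ge cn$ except with probability $C\mathrm e^{-cn}$. Also,
$$
\mathbb P_n(|\mathcal C(V_n)|\ge k)=\mathbb E_n[Z_{\ge k}/Z_{\ge1}],\qquad \mathbb E_n|\mathcal C(V_n)|=\mathbb E_n[\Sigma_n/Z_{\ge1}].
$$
Part (a) now follows from (2.3)–(2.4). Part (b) follows from (2.2) and Theorem 1.1, since $2\alpha-1=(\delta-1)/(\delta+1)$.

**Proof of Theorem 1.2(c).** Fix $k$ and $\varepsilon>0$. Let $H(x)$ indicate that $\Phi(x)>\varepsilon n$, or that $\sum_eY(e)\mathbb 1\{Y(e)\ge k\}$ differs from $|x|\bar\mu(k)$ by more than $\varepsilon n$. By Proposition 2.1(b) and the ergodic theorem, $\mathbb E[H^*]\to0$. Proposition 2.2 then shows that $Z_{\ge k}/n\to2\bar\mu(k)$ in probability. Hence, $\mathbb P_n(|\mathcal C(V_n)|\ge k)\to\bar\mu(k)/\bar\mu(1)$, and Proposition 2.1(a) completes the proof. ∎

**Proof of Corollary 1.4.** In the Edwards–Sokal coupling, the Potts model arises from $\mathbb P_n$ by coloring the clusters independently and uniformly. Thus, $\mathbb E[M_n^2]=(q-1)q^{-2}\,\mathbb E_n[\Sigma_n]\asymp n^{2\alpha}$, which also gives the upper bound in probability.

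For the lower bound, let $k=\lceil n^\alpha/\omega\rceil$. With probability tending to one as $n\to\infty$ and then $\omega\to\infty$, we have $Z_{\ge k}\ge c\omega^{1/\delta}n^\alpha$ and $|\mathcal C_{\max}|\le\omega^{1/(2\delta)}n^\alpha$. Then at least $c\omega^{1/(2\delta)}$ clusters have size at least $k$. By the Kolmogorov–Rogozin inequality, the conditional probability that $|M_n|\le k/4$ is at most $C\omega^{-1/(4\delta)}$. ∎

## 3 Preliminaries

In this section, we study the primal coordinate of the walk. Let $(\xi_i,\eta_i,\zeta_i)$ come from i.i.d. steps conditioned to be primal. Let $S_k,T_k,Y_k$ be the partial sums of the three coordinates, and let $\tau=\inf\{k:S_k=-1\}$. We use Karamata's Tauberian theorems and the monotone density theorem [6, Section 1.7 and Theorem 8.1.6].

### 3.1 A recursion for the primal walk

For $u,x\in(0,1]$, define
$$
w_\ell(u,x)=\mathbb E\big[u^{Y_\tau}x^{T_\tau};\tau=\ell+1\big],\qquad \pi_k(x)=\sum_{l\ge0}\binom{k+l}k2^{-k-l}w_l(1,x).
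$$

**Lemma 3.1 (Tutte's recursion).** *We have $w_0=ux/2$ and, for $\ell\ge1$,*
$$
w_\ell=\frac{(1-p)x}2\sum_{i+j=\ell-2}w_iw_j+\frac{px}2\sum_{k\ge0}\pi_k(x)\,w_{k+\ell-1}.\tag{3.1}
$$

*Proof.* We condition on the first step. It is $\mathsf h$ with probability $1/2$, which gives $w_0$. It is $\mathsf H$ with probability $(1-p)/2$. The walk must then descend twice by one unit, which gives the first sum.

Otherwise, the first step is a $\mathsf c$-excursion. Besides its $\mathsf F$, it consists of $l+1$ dual steps, whose walk first hits $-1$ at the last of them, and $k$ primal steps, whose walk stays non-negative. There are $\binom{k+l}k$ ways to interleave them. Summing over the dual steps gives the factor $\frac{px}2\pi_k(x)$.

The values of $\xi$ and $\zeta$ for the excursion are the sums of those of its $k$ primal steps. Replacing the excursion by these steps gives an arbitrary walk with $\tau=k+\ell$. This gives the second sum. ∎

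### 3.2 The hitting time

**Lemma 3.2 (Tail of the hitting time).** *Almost surely $\tau<\infty$, and $\mathbb P(\tau>\ell)\sim c\ell^{-\beta}$. Further, $\mathbb E[\xi]=0$, $\ \mathbb E[w^\xi]-1\sim c(1-w)^{1/\beta}$ as $w\uparrow1$, and $\mathbb P(\xi>r)\sim cr^{-1/\beta}$.*

*Proof.* Let $\sigma$ be the sum of $\tau$ independent standard exponential variables. On $\{\tau<\infty\}$, it has density $f(t)=\sum_\ell w_\ell(1,1)\mathrm e^{-t}t^\ell/\ell!$. Multiply (3.1) by $\mathrm e^{-t}t^{\ell-1}/(\ell-1)!$ and sum over $\ell$. This gives $f(0)=1/2$ and
$$
f'(t)+f(t)=\frac{1-p}2(f*f)(t)+p\int_0^\infty f(t+s)f(s)\,ds.
$$
Write $\int_0^\infty\mathrm e^{\mathrm iyt}f(t)\,dt=a+\mathrm ib$. We multiply the equation by $\cos(yt)$ and integrate, to obtain
$$
-\tfrac12+yb+a=\tfrac{1-p}2(a^2-b^2)+\tfrac p2(a^2+b^2).
$$
With $\vartheta_0=\pi\beta/2$, we have $1-2p=\cot^2\vartheta_0$. The last display therefore reads
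$$
(1-a)^2=b^2\cot^2\vartheta_0+2yb.\tag{3.2}
$$
At $y=0$, this gives $a=1$, so $\tau<\infty$ almost surely.

Let $g(z)=1-\mathbb E[\mathrm e^{-z\sigma}]$ for $\operatorname{Re}z\ge0$. Then $\operatorname{Re}g(z)>0$ for $z\ne0$, and $g(\mathrm iy)=1-a+\mathrm ib$. For $y>0$, (3.2) forces either $b>0$ or $b<-2y\tan^2\vartheta_0$. The second alternative fails for large $y$, so by continuity $b>0$ for all $y>0$.

Put $\vartheta(y)=\arg g(\mathrm iy)$. Then (3.2) gives $0<\vartheta(y)<\vartheta_0$ and
$$
\sin(\vartheta_0-\vartheta)\sin(\vartheta_0+\vartheta)=\frac{2y\sin\vartheta\,\sin^2\vartheta_0}{|g(\mathrm iy)|},
\qquad\text{so that}\qquad
\frac{\vartheta_0-\vartheta(y)}y\le\frac C{|g(\mathrm iy)|}.\tag{3.3}
$$

The function $\arg g$ is bounded and harmonic in the half-plane, so it is the Poisson integral of its boundary values. These are odd in $y$, and are $O(1/y)$ at infinity. Since also $g(\lambda)\to1$ as $\lambda\to\infty$,
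$$
\log g(\lambda)=-\frac2\pi\int_0^\infty\frac{y\,\vartheta(y)}{y^2+\lambda^2}\,dy,\qquad\lambda>0.\tag{3.4}
$$
The bound $\vartheta\le\vartheta_0$ shows that $g(\lambda)\ge c\lambda^\beta$ for $\lambda\le1$.

The positive harmonic function $\operatorname{Re}(1/g)$ dominates the Poisson integral of its boundary values, which are at least $\cos\vartheta_0/|g(\mathrm iy)|$. Hence, for $\lambda\le1$,
$$
\int_\lambda^{2\lambda}\frac{dy}{|g(\mathrm iy)|}\le\frac{C\lambda}{g(\lambda)}\le C\lambda^{1-\beta}.
$$
Summing over dyadic $\lambda$ and using (3.3), we find that $\int_0^1(\vartheta_0-\vartheta(y))\,dy/y<\infty$. By (3.4), $\log g(\lambda)-\beta\log\lambda$ thus has a finite limit as $\lambda\downarrow0$. Since $g(\lambda)=1-\mathbb E[(1+\lambda)^{-\tau}]$, the tail of $\tau$ follows.

Finally, $w=\mathbb E[t^\tau]$ satisfies $t\,\mathbb E[w^\xi]=1$, by conditioning on the first step. This gives the asymptotics of $\mathbb E[w^\xi]$. As $1/\beta\in(1,2)$, they imply that $\mathbb E[\xi]=0$, and they determine the tail of $\xi$. ∎

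### 3.3 The length of a step

We use the following elementary fact. Let $\chi\ge0$ satisfy $\mathbb E[1-u^\chi]\asymp(1-u)^a$ as $u\uparrow1$, where $a\in(0,1)$. Then, for $m\ge1$ and i.i.d. copies $\chi_i$,
$$
\mathbb E[\chi\wedge m]\asymp m^{1-a},\qquad\mathbb P(\chi\ge m)\asymp m^{-a},\qquad\mathbb P(\chi_1+\dots+\chi_j\ge m)\le Cjm^{-a}.\tag{3.5}
$$
The lower bound on the tail follows by comparing $\mathbb E[\chi\wedge Am]$ with $\mathbb E[\chi\wedge m]$ for large $A$.

**Lemma 3.3 (From sums to single steps).** *Let $\chi$ be $\eta$ or $\zeta$, and let $w=\mathbb E[u^{\chi_1+\dots+\chi_\tau}]$. Then $\mathbb E[1-u^\chi]\asymp(1-w)^{1/\beta}$ as $u\uparrow1$. Moreover,*
$$
\mathbb P(T_\tau\ge m)\asymp m^{-1/2},\qquad\mathbb P(\eta\ge m)\asymp\mathbb P(\nu\ge m)\asymp m^{-1/(2\beta)}.\tag{3.6}
$$

*Proof.* Conditioning on the first step gives $\mathbb E[w^\xi u^\chi]=1$. By Lemma 3.2,
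$$
\mathbb E[w^\xi(1-u^\chi)]=\mathbb E[w^\xi]-1\asymp(1-w)^{1/\beta}.
$$
We have $w^\xi\le1/w$. Also, $w^\xi\ge c$ outside the event $\{\xi>1/(1-w)\}$, which has probability $O((1-w)^{1/\beta})$. This proves the first claim.

While a step is read from right to left, the simple random walk counting orders minus burgers stays at or above $-1$. It ends at $\xi$. By optional stopping, $\mathbb E[w^\xi u^\eta]=1$ whenever $w\in(0,1)$ and $u=2/(w+1/w)$. By convexity in $\log w$, this equation has only one root $w\in(0,1)$ for given $u<1$. Hence, $1-\mathbb E[u^{T_\tau}]\asymp(1-u)^{1/2}$.

Now (3.5) gives the tails of $T_\tau$ and $\eta$. The tail of $\nu=(\eta-\xi)/2$ follows, since that of $\xi$ is lighter. ∎

## 4 Clusters in the unconditioned word

In this section, we prove Proposition 2.1. We write $\gamma=2/(2\beta+1)$, so that $\alpha\gamma=1/(2\beta)$ and $\gamma(\beta-1/2)=1/\delta$.

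### 4.1 Connection to Boltzmann maps

Give a map weight $v$ per vertex and weight $g_k$ per non-root face of degree $k$. Let $W_\ell$ be the total weight of the maps whose root face has degree $\ell$, with $W_0=v$. The bijection of [10] encodes maps with a marked vertex by multi-type trees, and gives the following formula (see [11, 12]). There are power series $r=v+\cdots$ and $s=g_1+\cdots$ in $v,g_1,g_2,\dots$, with non-negative coefficients, such that
$$
\partial_vW_\ell=\sum_j\frac{\ell!}{(j!)^2(\ell-2j)!}\,r^js^{\ell-2j}=\frac1\pi\int_0^\pi(s+2\sqrt r\cos t)^\ell\,dt.\tag{4.1}
$$

Deleting the root edge gives $W_\ell=\sum_{i+j=\ell-2}W_iW_j+\sum_{k\ge1}g_kW_{\ell+k-2}$. This is (3.1), with
$$
W_\ell=\frac{(1-p)x}2w_\ell(u,x),\qquad v=\frac{(1-p)ux^2}4,\qquad g_{k+1}=\frac{px}2\pi_k(x).
$$
The two solutions agree. Indeed, assign size 0 to $\mathsf h$, size 1 to $\mathsf H$, and to a $\mathsf c$-excursion one plus the total size of its primal steps. The decomposition in Lemma 3.1 lowers the total size by one, just as edge deletion lowers the number of edges by one. Induction identifies the contributions of each size.

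Write $w'_\ell=\partial_uw_\ell$, which is $x/2$ times the right-hand side of (4.1). Let $\Gamma(u,x)=s+2\sqrt r$. Both $r$ and $s$ are non-decreasing in $u$ and $x$, and are bounded away from zero for $u,x\ge1/2$. By Laplace's method, uniformly for $(r,s)$ in compact subsets of $(0,\infty)^2$,
$$
w'_\ell\sim c(r,s)\,x\,\Gamma^\ell\,\ell^{-1/2}\qquad(\ell\to\infty),\tag{4.2}
$$
where $c(r,s)$ is positive and continuous.

When $ux<1$, the sum of $w'_\ell$ over $\ell$ is finite, because $Y_\tau\le T_\tau$. Thus, $\Gamma<1$, and
$$
\mathbb E\big[Y_\tau u^{Y_\tau-1}x^{T_\tau}\big]=\frac x{2\sqrt{(1-\Gamma)(1-s+2\sqrt r)}}\asymp(1-\Gamma)^{-1/2}\qquad(u,x\ge1/2).\tag{4.3}
$$
By monotone convergence, $\Gamma(1,1)\le1$. In fact $\Gamma(1,1)=1$, since otherwise $\tau$ would have an exponential tail. In particular, $w'_\ell(1,1)\asymp(\ell+1)^{-1/2}$.

Put $D=1-\Gamma(u,x)$. By monotonicity, $s$ and $\sqrt r$ are within $D$ of their values at $(1,1)$. The sum in (4.1) is homogeneous of degree $\ell$ in $(s,\sqrt r)$, with non-negative coefficients. Hence,
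$$
0\le w'_\ell(1,1)-w'_\ell(u,x)\le C(\ell+1)^{-1/2}\min\{1,\ \ell D+1-x\}.\tag{4.4}
$$

**Lemma 4.1 (Distance to criticality).** *As $u\uparrow1$ and $x\uparrow1$,*
$$
1-\Gamma(u,1)\sim c(1-u)^\gamma,\qquad1-\Gamma(1,x)\le C(1-x)^{1/(2\beta)}.
$$
*Further, $\mathbb P(\tau=\ell)\sim c\ell^{-1-\beta}$ and $\mathbb P(\zeta\ge k)\asymp k^{-\gamma}$.*

*Proof.* We integrate (4.2) over $u$. The range where $u$ is bounded away from 1 is exponentially negligible, so
$$
\mathbb P(\tau=\ell+1)\sim c\,\ell^{-1/2}\int_0^1\Gamma(u,1)^\ell\,du.
$$
The right-hand side is monotone in $\ell$. By Lemma 3.2 and the monotone density theorem, it is asymptotic to $c\ell^{-1-\beta}$. Karamata's theorem now shows that $\{u:-\log\Gamma(u,1)\le y\}$ has Lebesgue measure $\sim cy^{\beta+1/2}$ as $y\downarrow0$. Since $\Gamma$ is monotone, this is the first claim.

Integrating (4.3) gives $1-\mathbb E[u^{Y_\tau}]\asymp(1-u)^{1-\gamma/2}=(1-u)^{\beta\gamma}$. By (3.5) and Lemma 3.3, $\mathbb P(Y_\tau\ge k)\asymp k^{-\beta\gamma}$ and $\mathbb P(\zeta\ge k)\asymp k^{-\gamma}$.

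Finally, let $x=\mathrm e^{-1/m}$ with $m$ large. Since $\alpha\beta\gamma=1/2$, (3.6) shows that $\mathbb P(Y_\tau\ge\varepsilon m^\alpha,\ T_\tau\le m)\ge cm^{-1/2}$ for a small fixed $\varepsilon$. Therefore, $\mathbb E[Y_\tau x^{T_\tau}]\ge cm^{\alpha-1/2}=cm^{1/(4\beta)}$. By (4.3), this bounds $1-\Gamma(1,x)$ as claimed. ∎

### 4.2 The cluster tail

Let $N_\ell$ be the number of dual steps preceding the $(\ell+1)$st primal step, which is negative binomial with mean $\ell+1$. Let $\bar\pi_\ell$ be the probability that the dual walk stays non-negative during its first $N_\ell$ steps. By Lemma 3.2, $\bar\pi_\ell\sim c\ell^{-\beta}$.

*Proof of Proposition 2.1(a).* An $\mathsf h$-excursion consists of an $\mathsf F$, a primal walk run until it hits $-1$, and a dual walk that survives meanwhile. Thus,
$$
\sum_ii\mu(i)u^{i-1}=\frac p2\sum_\ell\bar\pi_\ell\,w'_\ell(u,1).\tag{4.5}
$$
This is finite at $u=1$, since $\beta>1/2$. Let $D=1-\Gamma(u,1)$. When $\ell D\to t>0$, (4.2) gives $w'_\ell(1,1)-w'_\ell(u,1)\sim c\ell^{-1/2}(1-\mathrm e^{-t})$. By (4.4) and dominated convergence,
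$$
\sum_ii\mu(i)(1-u^{i-1})\sim cD^{\beta-1/2}\int_0^\infty t^{-\beta-1/2}(1-\mathrm e^{-t})\,dt\sim c(1-u)^{1/\delta}.
$$
Hence, $\bar\mu(k)\sim ck^{-1/\delta}$.

The number of letters $\mathsf h$ in the first $j$ steps of the infinite word is $\sum_{i\le j}\zeta_i+\sum_eY(e)$. We divide this identity by the number of letters in these steps. By the ergodic theorem, the number of $\mathsf h$'s gives $1/4$ in the limit, and $\sum_eY(e)$ gives $\bar\mu(1)$.

The remaining term tends to zero in probability. Indeed, $\sum_{i\le j}\zeta_i=O_{\mathbb P}(j^{\beta+1/2})$, while the longest step has order $j^{2\beta}$ letters, and $2\beta>\beta+1/2$. Thus, $\bar\mu(1)=1/4$. ∎

*Proof of Proposition 2.1(c).* Let $j=\lceil k^\gamma\rceil$. By Lemma 4.1, with probability bounded away from zero, one of the first $j$ steps has $\zeta\ge k$. By (3.5)–(3.6), these steps have more than $Ak^{1/\alpha}$ letters with probability at most $CA^{-1/(2\beta)}$. Take $A$ large. ∎

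### 4.3 Moments of the cluster sizes

**Lemma 4.2 (One-arm bound).** *In a two-sided i.i.d. word, the probability that a given letter is an $\mathsf h$ lying in no $\mathsf h$-excursion with at most $m$ letters is at most $Cm^{\alpha-1}$.*

*Proof.* Let each $\mathsf h$-excursion $e$ with at most $m$ letters send unit mass from its $\mathsf F$ to each of the $Y(e)$ letters of its cluster. By stationarity, and since $\bar\mu(1)=\mathbb P(X_1=\mathsf h)$, the probability in question equals
$$
\mathbb E\big[Y(e);\ \text{the first step is an $\mathsf h$-excursion $e$ with more than $m$ letters}\big].
$$
On this event, either the primal or the dual steps of $e^-$ have at least $m/2$ letters. Put $J=m^{1/(2\beta)}$ and $x=\mathrm e^{-1/m}$.

By (4.4) and Lemma 4.1, the first case contributes at most
$$
C\sum_\ell\bar\pi_\ell\,\mathbb E\big[Y_\tau(1-x^{T_\tau});\tau=\ell+1\big]\le C\sum_{\ell\ge1}\ell^{-\beta-1/2}\min\{1,\ell/J\}.\tag{4.6}
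$$
For the second case, note that
$$
\mathbb P(\tau>l,\ T_l\ge m/2)\le\frac2m\sum_{i\le l}\mathbb P(\tau\ge i)\,\mathbb E[\eta\wedge m]\le\frac{Cl^{1-\beta}}J.
$$
Averaged over $l=N_\ell$, the left-hand side is thus at most $C(\ell+1)^{-\beta}\min\{1,(\ell+1)/J\}$. Multiplying by $w'_\ell(1,1)$ and summing again gives the right-hand side of (4.6). That sum is at most $CJ^{1/2-\beta}=Cm^{\alpha-1}$. ∎

*Proof of Proposition 2.1(b).* We first bound the moments of $\Phi$, in the way that cluster moments are bounded by one-arm probabilities in [7]. Let $\Delta=1-\alpha<1/4$. Take $1\le t_1\le\dots\le t_r\le m$, put $t_0=0$ and $t_{r+1}=m+1$, and let $d_i=t_{i+1}-t_i$.

The windows $\{t:|t-t_i|<(d_{i-1}\wedge d_i)/2\}$ are disjoint. A free letter is also free in its window. By independence and Lemma 4.2, the probability that all $r$ letters are free $\mathsf h$'s is at most
$$
C^r\prod_{i=1}^r\big((1+d_{i-1})^{-\Delta}+(1+d_i)^{-\Delta}\big).
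$$
Expanding gives $2^r$ products $\prod_{i=0}^r(1+d_i)^{-e_i\Delta}$, where $e_i\in\{0,1,2\}$ and $\sum_ie_i=r$. Some gap is at least $m/(r+1)$, and it is determined by the others. Summing over the other gaps, and using $2\Delta<1$, bounds each product's total by $C^rm^{r\alpha}$. Hence,
$$
\mathbb E[\Phi(X^{(m)})^r]\le C^rr!\,m^{r\alpha},\qquad\text{so that}\qquad\|\Phi(X^{(m)})\|_r\le Crm^\alpha.
$$

Now cut a word $y$ into two parts $y'$ and $y''$. The free letters of $y$, and the clusters of the excursions that cross the cut, are disjoint sets of letters that are free in $y'$ or in $y''$. Therefore,
$$
\Sigma(y)\le\Sigma(y')+\Sigma(y'')+2\Phi(y')\Phi(y'').
$$
It follows that $a_m=\|\Sigma(X^{(m)})\|_r$ satisfies $a_m\le a_{\lfloor m/2\rfloor}+a_{\lceil m/2\rceil}+Cr^2m^{2\alpha}$. Since $2\alpha>1$, induction gives the claim. ∎

## 5 Conditioning on the number of edges

In this section, we prove Proposition 2.2. Steps are no longer conditioned to be primal. We write $K=n^{1/(2\beta)}$, which will be the order of the longest loop.

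### 5.1 A two-dimensional Otter–Dwass formula

**Lemma 5.1 (Rooting on a loop).** *Let $\Lambda_L$ be the number of loops of length $L$. For every function $G\ge0$ of the multisets of cluster sizes and loop lengths,*
$$
\Pi_n\,\mathbb E_n[G\Lambda_L]=\frac{32n}{L(L+1)(L+2)}\,\mathbb E[G;\mathcal A_L].\tag{5.1}
$$

*Proof.* The law $\mathbb P_n$ is invariant under moving the root to a uniform corner. Thus,
$$
\mathbb E_n[G\Lambda_L]=\frac{2n}L\,\mathbb E_n[G;\text{ the root loop has length }L].
$$
The event on the right corresponds to balanced words with $k$ primal and $l$ dual steps, where $k+l=L$. The choice and order of the types have total probability $2^{-L}\binom Lk$.

Append a step $\mathsf h$ to the primal walk and a step $\mathsf c$ to the dual walk. Each has conditional probability $1/2$. The new walks first hit $-1$ at times $k+1$ and $l+1$, and contain $n+2$ burgers. The added $\mathsf h$ accounts for the root vertex.

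The function $G$ does not depend on the order of the steps. By the cycle lemma, we may replace the two first-passage conditions by the condition that both walks end at $-1$, at the price of the factor $1/((k+1)(l+1))$. Finally,
$$
2^{-L}\binom Lk\frac4{(k+1)(l+1)}=\frac{16}{(L+1)(L+2)}\,2^{-L-2}\binom{L+2}{k+1}.
$$
Summing over $k$ proves (5.1). ∎

**Lemma 5.2 (Local upper bound).** *The characteristic function $\varphi$ of $\mathbf R_1$ satisfies, on $[-\pi,\pi]^3$,*
$$
|\varphi(\theta)|\le\exp\big(-c(|\theta_1|^{1/\beta}+|\theta_2|^{1/\beta}+|\theta_3|^{1/(2\beta)})\big).\tag{5.2}
$$
*Consequently, $\sup_{\mathbf y}\mathbb P(\mathbf R_L=\mathbf y)\le CL^{-4\beta}$ and $\sup_{\mathbf y}\mathbb P(\mathbf S_L=\mathbf y)\le CL^{-2\beta}$.*

*Proof.* The steps $\mathsf{cF},\mathsf h,\mathsf c,\mathsf H$ give the values $(0,0,1)$, $(-1,0,1)$, $(0,-1,1)$ and $(1,0,0)$. Their differences generate $\mathbb Z^3$, so it suffices to consider small $\theta$. By symmetry, assume that $|\theta_1|\ge|\theta_2|$. Comparing a primal step with the step $\mathsf{cF}$ gives
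$$
1-|\varphi(\theta)|^2\ge c\,\mathbb E\big[1-\cos(\theta_1\xi+\theta_3(\nu-1))\big].
$$
By the two-sided tail bounds on $\xi$ and $\nu$, there exists $A\ge1$ such that, for all $r\ge1$, both events
$$
\{r\le\xi\le Ar,\ \nu\le Ar^2\},\qquad\{r^2\le\nu-1\le Ar^2,\ |\xi|\le Ar\}
$$
have probability at least $cr^{-1/\beta}$.

If $|\theta_3|\le4A^3\theta_1^2$, use the first event with $r=\varepsilon/|\theta_1|$, where $\varepsilon=1/(8A^4)$. The argument of the cosine then has absolute value in $[\varepsilon/2,1]$. Otherwise, use the second event with $r=(A|\theta_3|)^{-1/2}$. The absolute value is then in $[1/(2A),2]$. In both cases, (5.2) follows. The last two claims follow by Fourier inversion. ∎

Since the halves are independent, we can condition on one half and apply Lemma 5.2 to the other. For every function $H\ge0$ of a word, this gives
$$
\mathbb E[H(x_i);\mathcal A_L]\le CL^{-4\beta}\,\mathbb E\big[H(x_i);|x_i|\le2n+2\big],\qquad i=1,2.\tag{5.3}
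$$

### 5.2 The existence of long loops

Let $Q_L$ be the event that $\mathbf S$ stays in the quadrant for $L$ steps. Given that a letter is $\mathsf F$, its excursion has $\mathcal L>L$ with probability $\mathbb P(Q_L)$. Given the types of the steps, the two coordinates are independent, so Lemma 3.2 yields
$$
\mathbb P(Q_L)\asymp L^{-2\beta}.\tag{5.4}
$$

**Lemma 5.3 (Long words contain long loops).** *The probability that no $\mathsf F$ among $X_1,\dots,X_m$ ends an excursion with $\mathcal L>L$ is at most $C\exp(-cmL^{-2\beta})$.*

*Proof.* We use the second moment method. First, for any function $\psi\ge0$ of a step, with $\psi_i$ its value at step $i$,
$$
\mathbb E\Big[\sum_{i\le L}\psi_i;\ Q_L\Big]\le CL^{1-2\beta}\,\mathbb E[\psi_1].\tag{5.5}
$$
Indeed, suppose that step $i$ is primal. Then $Q_L$ requires the primal coordinate to survive the first $i-1$ steps, and the dual coordinate to survive the $L-1$ steps other than $i$. These conditions do not involve step $i$. Conditioning on the types, and applying the Cauchy–Schwarz inequality to the two binomial counts, bounds their probability by $Ci^{-\beta}L^{-\beta}$. The dual case is the same, and summing over $i$ gives (5.5).

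Let $M=\lceil AL^{2\beta}\rceil$. Let $E_t$ be the event that $X_t=\mathsf F$, and that the next $L$ steps stay in the quadrant and have at most $M$ letters. By (5.5) with $\psi=\eta\wedge M$, the probability that $Q_L$ occurs with more than $M$ letters is at most $CA^{-1/(2\beta)}L^{-2\beta}$. We fix $A$ so large that $\mathbb P(E_t)\asymp L^{-2\beta}$. Then $N=\sum_{t\le M}\mathbb 1_{E_t}$ has mean of order one.

Consider pairs $t<t'\le M$ for which $E_t$ and $E_{t'}$ occur. By the strong Markov property, pairs in which $t'$ lies beyond the $L$ steps following $t$ have expected number at most $(\mathbb EN)^2$.

For the other pairs, let $\psi$ count the letters $\mathsf F$, among the first $M$ letters of a step, whose excursions have $\mathcal L>L$. The event $\{\eta\ge j\}$ is determined by $X_1,\dots,X_{j-1}$, so
$$
\mathbb E[\psi_1]\le\mathbb E[\eta\wedge M]\,\mathbb P(Q_L)\le C/L.
$$
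By (5.5), these pairs have expected number at most $CML^{-2\beta}\le C$.

Thus, $\mathbb E[N^2]\le C$, and $\mathbb P(N\ge1)\ge c$. This event depends only on the first $2M$ letters. Applying it to disjoint blocks of that length proves the lemma. ∎

### 5.3 Proof of Proposition 2.2

**The upper bound on $\Pi_n$.** Let $\mathcal M_L$ be the event that $\mathcal A_L$ occurs and no loop is longer than $L$. On this event, one half has at least $n$ letters, and none of its excursions has $\mathcal L>L$. By (5.3) and Lemma 5.3,
$$
\mathbb P(\mathcal M_L)\le CL^{-4\beta}\mathrm e^{-c(K/L)^{2\beta}}.\tag{5.6}
$$
Every configuration has a longest loop. Hence, by Lemma 5.1, for every $G\ge0$,
$$
\Pi_n\mathbb E_n[G]\le Cn\sum_{L\ge1}L^{-3}\,\mathbb E[G;\mathcal M_L].\tag{5.7}
$$
Let $G$ and $H$ be as in the proposition. By (5.3), $\mathbb E[G^2;\mathcal A_L]\le CL^{-4\beta}\|H^*\|_2^2$. The Cauchy–Schwarz inequality and (5.6) then give
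$$
\Pi_n\mathbb E_n[G]\le Cn\|H^*\|_2\sum_{L\ge1}L^{-3-4\beta}\mathrm e^{-c(K/L)^{2\beta}}\le Cn^{-1-1/\beta}\|H^*\|_2.\tag{5.8}
$$
Taking $G=H=1$ gives $\Pi_n\le Cn^{-1-1/\beta}$. In view of (5.8), it only remains to prove the matching lower bound.

**A local lower bound.** Since $\Pi_n>0$ for every $n$, it suffices to show that every sequence $n\to\infty$ has a subsequence along which $n^{1+1/\beta}\Pi_n$ stays bounded away from zero.

Divide the three coordinates of $\mathbf R_{\lfloor K\rfloor}$ by $\sqrt n,\sqrt n$ and $n$. The resulting vectors are tight, by the tail bounds on $\xi$ and $\nu$ and since $\mathbb E[\xi]=0$. Along a subsequence, they converge to an infinitely divisible law. The rescaled $\mathbf R_{\lfloor tK\rfloor}$ then converges to the associated Lévy process at time $t$.

By (5.2), this process has densities $f_t(\mathbf y)$ that are jointly continuous for $t>0$. Fourier inversion and dominated convergence give
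$$
n^2\,\mathbb P\big(\mathbf R_L=(-1,-1,j)\big)\to f_t(0,0,y)\qquad\text{when }L/K\to t>0,\ j/n\to y.\tag{5.9}
$$
Let $\mathcal D$ be the set of $y>0$ such that $f_t(0,0,y)>0$ for some $t>0$. It is open, and by the Chapman–Kolmogorov equation it is closed under addition. We claim that it meets $(0,\varepsilon)$ for every $\varepsilon>0$.

By the Otter–Dwass formula and Lemma 4.1, the primal walk satisfies $\mathbb P(S_k=-1)=k\,\mathbb P(\tau=k)\sim ck^{-\beta}$. Conditioning on the types gives $\mathbb P(\mathbf S_L=(-1,-1))\ge cL^{-2\beta}$ for large $L$. On the other hand, split the $L=\lfloor tK\rfloor$ steps into two equal parts, up to rounding. By (3.5) and Lemma 5.2,
$$
\mathbb P\big(\mathbf S_L=(-1,-1),\ \nu_1+\dots+\nu_L>\varepsilon n\big)\le CL^{-2\beta}\,t\,\varepsilon^{-1/(2\beta)}.
$$
For small $t$, we conclude from (5.9) and bounded convergence that $\int_0^\varepsilon f_t(0,0,y)\,dy>0$. This proves the claim.

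An open additive semigroup in $(0,\infty)$ with arbitrarily small elements is all of $(0,\infty)$. Hence, $1\in\mathcal D$. By continuity and (5.9), there exist $0<a<a'$ and $c_1>0$ such that, for large $n$ in the subsequence,
$$
\mathbb P(\mathcal A_L)\ge2c_1n^{-2}\qquad\text{for all }L\in[aK,a'K].\tag{5.10}
$$

**The lower bound on $\Pi_n$.** From here on, constants may depend on the subsequence. Let $N$ be the number of loops of length at least $aK$. By (5.4), the expected number of letters $\mathsf F$ among $X_1,\dots,X_{2n+2}$ whose excursions have $\mathcal L\ge aK$ is bounded. Thus, by (5.3), $\mathbb E[N;\mathcal A_L]\le Cn^{-2}$ for $L\in[aK,a'K]$.

By (5.10) and Markov's inequality, there is a constant $M$ such that $\mathbb P(\mathcal A_L,\ N\le M)\ge c_1n^{-2}$ for all these $L$. Since $\sum_{L\ge aK}\Lambda_L=N$, Lemma 5.1 finally gives
$$
\Pi_n\ge\frac1M\sum_{aK\le L\le a'K}\Pi_n\,\mathbb E_n[\Lambda_L;N\le M]\ge c\,n\,K^{-2}\,n^{-2}=c\,n^{-1-1/\beta}.
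$$
This completes the proof of Proposition 2.2. ∎

## References

[1] M. Albenque and L. Ménard. Geometric properties of spin clusters in random triangulations coupled with an Ising model. Preprint (2022).

[2] N. Berestycki and W. Da Silva. Critical behaviour of the fully packed loop-$O(n)$ model on planar triangulations. Preprint (2025).

[3] N. Berestycki, B. Laslier and G. Ray. Critical exponents on Fortuin–Kasteleyn weighted planar maps. *Comm. Math. Phys.* 355 (2017).

[4] O. Bernardi and M. Bousquet-Mélou. Counting colored planar maps: algebraicity results. *J. Combin. Theory Ser. B* 101 (2011).

[5] O. Bernardi, N. Curien and G. Miermont. A Boltzmann approach to percolation on random triangulations. *Canad. J. Math.* 71 (2019).

[6] N. H. Bingham, C. M. Goldie and J. L. Teugels. *Regular Variation*. Cambridge University Press (1987).

[7] C. Borgs, J. T. Chayes, H. Kesten and J. Spencer. Uniform boundedness of critical crossing probabilities implies hyperscaling. *Random Structures Algorithms* 15 (1999).

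[8] G. Borot, J. Bouttier and E. Guitter. Loop models on random maps via nested loops: the case of domain symmetry breaking and application to the Potts model. *J. Phys. A* 45 (2012).

[9] D. V. Boulatov and V. A. Kazakov. The Ising model on a random planar lattice: the structure of the phase transition and the exact critical exponents. *Phys. Lett. B* 186 (1987).

[10] J. Bouttier, P. Di Francesco and E. Guitter. Planar maps as labeled mobiles. *Electron. J. Combin.* 11 (2004).

[11] J. Bouttier and E. Guitter. Planar maps and continued fractions. *Comm. Math. Phys.* 309 (2012).

[12] T. Budd. The peeling process of infinite Boltzmann planar maps. *Electron. J. Combin.* 23 (2016).

[13] M. Gaudin and I. Kostov. $O(n)$ model on a fluctuating planar lattice: some exact results. *Phys. Lett. B* 220 (1989).

[14] E. Gwynne, C. Mao and X. Sun. Scaling limits for the critical Fortuin–Kasteleyn model on a random planar map I: cone times. *Ann. Inst. Henri Poincaré Probab. Stat.* 55 (2019).

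[15] E. Gwynne and X. Sun. Scaling limits for the critical Fortuin–Kasteleyn model on a random planar map II: local estimates and empty reduced word exponent. *Electron. J. Probab.* 22 (2017). Part III: finite volume case, preprint (2015).

[16] R. van der Hofstad. Critical behavior in inhomogeneous random graphs. *Random Structures Algorithms* 42 (2013); arXiv:0902.0216.

[17] V. G. Knizhnik, A. M. Polyakov and A. B. Zamolodchikov. Fractal structure of 2D quantum gravity. *Modern Phys. Lett. A* 3 (1988).

[18] J.-F. Le Gall and G. Miermont. Scaling limits of random planar maps with large faces. *Ann. Probab.* 39 (2011).

[19] L. Ménard. Percolation probability and critical exponents for site percolation on the UIPT. *Canad. J. Math.* 75 (2023); arXiv:2201.11920.

[20] O. Schramm, S. Sheffield and D. B. Wilson. Conformal radii for conformal loop ensembles. *Comm. Math. Phys.* 288 (2009).

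[21] S. Sheffield. Quantum gravity and inventory accumulation. *Ann. Probab.* 44 (2016).

[22] N. Tokka. Ising model with external magnetic field on random planar maps: critical exponents. Preprint (2025).

[23] OpenAI. Random walks on critical FK–Ising maps and Liouville Brownian motion. Preprint, github.com/openai/math (2026).
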